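# Diffusive Limits of the Boltzmann Equation with Rough In-Flow Data: Classification and Flexibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the diffusive limits of the hard-sphere Boltzmann equation when the solution is only known to be an $O(\varepsilon)$ perturbation of a Maxwellian. No bound on the entropy production and no regularity of the boundary data are assumed.

We prove that every limit solves the incompressible Navier–Stokes–Fourier (INSF) system coupled to a damped transport equation for a measure, which describes sound of wavelength $\varepsilon^{1/2}$. The measure vanishes if the time derivative of the in-flow fluctuation is $o(\varepsilon^{-3/2})$. At the threshold $O(\varepsilon^{-3/2})$ the INSF equations disappear altogether: every smooth divergence-free velocity, together with any smooth temperature, is the weak limit of uniformly bounded fluctuations solving the unforced Boltzmann equation.

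The proofs rest on an energy law and a momentum law for filtered acoustic fields, and on writing an arbitrary force as a positive superposition of attenuated beams.

## 1. Introduction

A gas that stays within $O(\varepsilon)$ of equilibrium, where $\varepsilon$ is the Knudsen number, is expected to obey the INSF system on the diffusive time scale. For closed containers this is known in great generality. For open systems it has been proved when the incoming particles are very close to equilibrium or their distribution is regular. Ouyang and Wu [18] reached general bounded domains with a leading-order Knudsen layer, for small in-flow data that are Lipschitz in time and smooth along the boundary.

We ask whether the size $O(\varepsilon)$ alone forces the INSF limit, and if not, which limits can occur. Standard facts and notation are collected in the Appendices.

### 1.1. Setup and Assumptions

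Let $\Omega\subset\mathbb R^3$ be a domain and $\mathcal O:=(0,T)\times\Omega$. We consider the hard-sphere equation
$$\varepsilon\partial_t\mathfrak F+v\cdot\nabla_x\mathfrak F=\varepsilon^{-1}Q[\mathfrak F,\mathfrak F]\quad\text{in }\mathcal O\times\mathbb R^3. \tag{1.1}$$
Write $\mathfrak F=\mu+\varepsilon\mu^{1/2}f^\varepsilon$ with $\mu:=(2\pi)^{-3/2}e^{-|v|^2/2}$. Then
$$\varepsilon\partial_tf^\varepsilon+v\cdot\nabla_xf^\varepsilon+\varepsilon^{-1}\mathcal L[f^\varepsilon]=\Gamma[f^\varepsilon,f^\varepsilon]. \tag{1.2}$$
When $\Omega$ is bounded and smooth, $f^\varepsilon_b$ denotes the in-flow data, that is, the trace of $f^\varepsilon$ on $(0,T)\times\gamma_-$. We set $w:=\mu^{-1/4}$ and
$$\mathfrak M[\rho,u,\theta]:=\mu^{1/2}\Big(\rho+v\cdot u+\tfrac{|v|^2-3}{2}\theta\Big).$$

### 1.2. Limit System

Let $\gamma_1,\gamma_2>0$ be the viscosity and the thermal diffusivity, and set $c:=\sqrt{5/3}$ and $\alpha:=(2\gamma_1+\gamma_2)/3$. The unknowns are $(\rho,u,\theta)$ and a nonnegative measure $\mathfrak m$ in $(t,x,k)\in\mathcal O\times(\mathbb R^3\setminus\{0\})$:
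$$\begin{cases}
\nabla\cdot u=0,\qquad \rho+\theta=P(t),\\[2pt]
\partial_tu+\nabla\cdot(u\otimes u)-\gamma_1\Delta u+\nabla p=\dfrac\alpha c\displaystyle\int|k|\,k\;\mathfrak m(\mathrm dk),\\[6pt]
\partial_t\big(\theta-\tfrac25P\big)+\nabla\cdot(u\theta)-\gamma_2\Delta\theta=\dfrac{2\alpha}5\displaystyle\int|k|^2\,\mathfrak m(\mathrm dk),\\[6pt]
c\,\dfrac k{|k|}\cdot\nabla_x\mathfrak m+2\alpha|k|^2\mathfrak m=0.
\end{cases} \tag{1.3}$$
For $\mathfrak m=0$ this is the INSF system, with the thermodynamic pressure $P$ allowed to depend on time.

### 1.3. Main Results

**Theorem 1.1 (Classification).** *Let $\Omega$ be any domain. Let $f^\varepsilon$ be distributional solutions of (1.2), bounded in $L^4_{\rm loc}(\mathcal O;L^2_\nu)$ as $\varepsilon\to0$. Then along a subsequence $f^\varepsilon\rightharpoonup\mathfrak M[\rho,u,\theta]$, and there is a measure $\mathfrak m\ge0$ such that (1.3) holds in the sense of distributions. The measure $(1+|k|^2)\mathfrak m$ has finite mass over compact subsets of $\mathcal O$.*

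**Theorem 1.2 (Validity of the INSF Limit).** *Let $\Omega$ be bounded and smooth. Let the solutions $f^\varepsilon$ be bounded in $L^4(\mathcal O;L^2_\nu)$, with $f^\varepsilon_b\in L^2((0,T)\times\gamma_-)$. Assume that for every $J_0\in C_c^\infty(\mathbb R)$ of mean zero and every interval $I\Subset(0,T)$,*
$$\int J_0(\tau)\,f_b^\varepsilon(t-\varepsilon^{3/2}\tau)\,\mathrm d\tau\longrightarrow0\quad\text{in }L^2(I\times\gamma_-). \tag{1.4}$$
*Then $\mathfrak m=0$ in Theorem 1.1.*

Condition (1.4) says that the data carry no energy at time frequency $\varepsilon^{-3/2}$. It holds if $\|\partial_tf_b^\varepsilon\|_{L^2}=o(\varepsilon^{-3/2})$, and also if $f_b^\varepsilon$ converges strongly in $L^2$. It requires no regularity in $x$ or $v$. The next theorem shows that $o$ cannot be replaced by $O$.

**Theorem 1.3 (Flexibility).** *Let $\Omega$ be bounded and smooth. Let $u,\theta\in C^\infty([0,T]\times\overline\Omega)$ with $\nabla\cdot u=0$.*

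*(i) There are constants $\Lambda,M$ and, for all small $\varepsilon$, nonnegative mild solutions of (1.1) on $[0,T]$ such that*
$$\|wf^\varepsilon\|_\infty+\|wf_b^\varepsilon\|_\infty+\varepsilon^{3/2}\|w\,\partial_tf_b^\varepsilon\|_\infty\le M,\qquad f^\varepsilon\overset*\rightharpoonup\mathfrak M[-\Lambda t-\theta,\,u,\,\theta]. \tag{1.5}$$
*The constant $M$ can be taken arbitrarily small if $\|(u,\theta)\|_{C^{12}}$ is small enough.*

*(ii) Suppose that $u$ vanishes on $\partial\Omega$ and near $t=0$. Then there are nonnegative solutions obeying a bound as in (1.5), whose limit has velocity $u$, and such that*
$$f^\varepsilon|_{t=0}=0,\qquad f_b^\varepsilon\overset*\rightharpoonup0 .$$

Thus **a smooth pair $(u,\theta)$ is the velocity and temperature of a diffusive limit of bounded fluctuations if and only if $\nabla\cdot u=0$.** By (ii), the limiting initial and boundary data may both be the equilibrium while the limiting flow is arbitrary.

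**Remark 1.1.** In (1.3) the modulus of the force is at most $\frac5{2c}$ times the heat source. So wherever a limit satisfies the unforced temperature equation, it also satisfies the unforced Navier–Stokes equation.

**Remark 1.2.** Suppose $\Omega=\mathbb R^3$ and $wf^\varepsilon$ is uniformly bounded, with no decay in $x$. Then $\mathfrak m=0$. Indeed, $\mathfrak m$ is uniformly locally finite, and it suffices to test its equation with $\phi(t)e^{-\eta\langle x\rangle}\mathbf 1_{|k|\ge r}$, where $\phi\geq0$ and $c\eta<2\alpha r^2$.

**Remark 1.3.** The uniform bound is a hypothesis in Theorems 1.1 and 1.2, and a conclusion in Theorem 1.3. The first two theorems identify the equations in the interior, not the limiting boundary conditions. The convergence in Theorem 1.3 is in general only weak, because strong convergence forces $\mathfrak m=0$.

## 2. Background and Methodology

### 2.1. Literature Review

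The program of Bardos–Golse–Levermore [2] was carried further by Lions–Masmoudi [16] and completed for cutoff kernels by Golse–Saint-Raymond [10]. Reflecting walls were treated by Jiang–Masmoudi [13], and well-prepared incoming data by Jiang–Zhang [14]. These works use a bound on the entropy production, which in our variables corresponds to $(\mathbf I-\mathbf P)[f^\varepsilon]=O(\varepsilon)$. For strong solutions we refer to Esposito–Guo–Kim–Marra [7] and Guo–Jung–Zhou [12] for reflecting walls, and to Ouyang–Wu [18] for the in-flow problem. In all these results the limit is INSF.

The local argument of Lions–Masmoudi [16] shows that acoustic waves contribute only a gradient to the convection term when their damping is negligible. Lemma 3.5 keeps the damping terms in their identity. The damping rate $\alpha$ is the one found in the spectral analysis of Ellis–Pinsky [6].

That attenuated sound drives a mean flow is classical physics, due to Eckart [5]; see also Lighthill [15]. The sources in (1.3) are the streaming force and the heating of that theory. The point of Theorem 1.1 is that, with no ansatz on the solutions, they are the only possible corrections.

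We use semiclassical measures [8, 17], a Hilbert expansion in the style of Caflisch [3] with one oscillating phase, and Guo's $L^2$–$L^\infty$ method [11]. Rapid switching between controls is the relaxation principle of control theory, applied to fluids by Agrachev–Sarychev [1]. Theorem 1.3 resembles the h-principles of De Lellis–Székelyhidi [4], but it uses no convex integration. We are not aware of earlier versions of Theorems 1.1–1.3 in the literature.

### 2.2. Difficulty

A uniform bound on $f^\varepsilon$ yields only $(\mathbf I-\mathbf P)[f^\varepsilon]=O(\varepsilon^{1/2})$. The viscous stress is then unbounded, and the moments need not be compact in $x$.

This loss is real. A sound wave of wave number $|\xi|$ is absorbed over a distance of order $(\varepsilon|\xi|^2)^{-1}$. Longer waves cross the domain undamped, and shorter ones die at the wall. Waves with $|\xi|\simeq\varepsilon^{-1/2}$, hence with time frequency $\varepsilon^{-3/2}$, deposit their momentum in the bulk.

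### 2.3. Methodology – Classification

We mollify at the acoustic scales $(\varepsilon^{3/2},\varepsilon^{1/2})$ in $(t,x)$. An elliptic estimate shows that finer scales carry little energy. After mollification the vorticity and the entropy mode solve heat equations with bounded fluxes, so they are compact. The remaining modes solve a damped wave system. Its energy law gives the transport equation and the heating, and its momentum law gives the force.

### 2.4. Methodology – Flexibility

We construct exact solutions that carry one beam at a time. The in-flow data are taken to be the trace of an interior expansion, so no boundary layer appears.

A Fourier decomposition along the complex frequencies $-d+i\xi$ writes any force and heat source as a positive superposition of beams, up to a gradient and a constant. Switching rapidly between the beams realizes this superposition with an amplitude independent of their number.

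## 3. Classification of the Limits

Throughout, $h:=\varepsilon^{1/2}$, $Z:=\varepsilon\partial_t+v\cdot\nabla_x$ and $g^\perp:=(\mathbf I-\mathbf P)[g]$. In this section $O(\cdot)$ and $o(\cdot)$ refer to $L^2_{\rm loc}(\mathcal O)$, and $\lim$ denotes a limit in distributions. We write $f$ for $f^\varepsilon$.

### 3.1. Conservation Laws

Let $\mathbf P[f]=\mathfrak M[\rho^\varepsilon,u^\varepsilon,\theta^\varepsilon]$, and set
$$\beta:=\tfrac{2c}5,\qquad q^\varepsilon:=(\rho^\varepsilon+\theta^\varepsilon)/c,\qquad s^\varepsilon:=\theta^\varepsilon-\beta q^\varepsilon .$$
Note that $c\beta=2/3$. Testing (1.2) against the collision invariants gives
$$\begin{aligned}
&\varepsilon\partial_tu^\varepsilon+c\nabla q^\varepsilon+\nabla\cdot\langle\overline{\mathscr B},f\rangle=0,\\
&\varepsilon\partial_tq^\varepsilon+c\nabla\cdot u^\varepsilon+\beta\nabla\cdot\langle\overline{\mathscr A},f\rangle=0,\\
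&\varepsilon\partial_ts^\varepsilon+\tfrac25\nabla\cdot\langle\overline{\mathscr A},f\rangle=0 .
\end{aligned}\tag{3.1}$$
Testing against $\mathscr B$ and $\mathscr A$, and using (C.1)–(C.2), gives
$$\begin{aligned}
\varepsilon^{-1}\langle\overline{\mathscr B},f\rangle&=-\gamma_1\sigma(u^\varepsilon)+\langle\mathscr B,\Gamma[f,f]-Zf^\perp\rangle,\\
\varepsilon^{-1}\langle\overline{\mathscr A},f\rangle&=-\tfrac52\gamma_2\nabla\theta^\varepsilon+\langle\mathscr A,\Gamma[f,f]-Zf^\perp\rangle,
\end{aligned}\tag{3.2}$$
where $\sigma(u):=\nabla u+\nabla u^T-\frac23(\nabla\cdot u)\mathrm I$.

### 3.2. Energy Estimate

For real $J\in C_c^\infty(\mathbb R^4)$ define
$$g_J(t,x):=\int J(\tau,y)\,g(t-\varepsilon h\tau,\,x-hy)\,\mathrm d\tau\,\mathrm dy .$$
This is the Fourier multiplier $\widehat J(\zeta)$, where $\zeta=(\kappa,k)$ is the frequency scaled so that $h\varepsilon\partial_t$ and $h\nabla$ have symbols $i\kappa$ and $ik$. We will repeatedly use the following rule: *applying $h\varepsilon\partial_t$ or $h\nabla$ to $g_J$ only replaces $J$ by one of its derivatives.*

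**Lemma 3.1.** *We have $|f^\perp|_\nu=O(h)$ and $h|Zf|_{1/\nu}=O(1)$. Moreover, for every $g$ with compact support in $(t,x)$,*
$$|\zeta|\,|\mathbf P\hat g|_2\lesssim|\zeta|\,|\hat g^\perp|_\nu+h\,|\widehat{Zg}|_{1/\nu}. \tag{3.3}$$

*Proof.* By (A.2), $|\Gamma[f,f]|_{1/\nu}=O(1)$. Test (1.2) against $\chi^2f$ with $\chi\in C_c^\infty(\mathcal O)$. This is justified by mollification in $(t,x)$, because $|v|\lesssim\nu$. Since $\Gamma[f,f]\perp\mathcal N$, the coercivity (A.1) gives
$$\varepsilon^{-1}\|\chi f^\perp\|_\nu^2\lesssim1+\|\chi f^\perp\|_\nu .$$
This proves the first bound, and the second follows from (1.2).

For $|\zeta|=1$, multiplication by $\kappa+v\cdot k$ is injective on the finite-dimensional space $\mathcal N$. By compactness and homogeneity, $|\zeta||\mathbf P\hat g|_2\lesssim|(\kappa+v\cdot k)\mathbf P\hat g|_{1/\nu}$. Finally, $i(\kappa+v\cdot k)\hat g=h\widehat{Zg}$ and $|(\kappa+v\cdot k)\hat g^\perp|_{1/\nu}\lesssim|\zeta||\hat g^\perp|_\nu$. ∎

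**Corollary 3.2.** *Fix an even $J$ with $\int J=1$, and let $J^R:=R^4J(R\,\cdot)$. On each compact subset of $\mathcal O$, with constants independent of $R\ge1$,*
$$\limsup_{\varepsilon\to0}\|\mathbf Pf-(\mathbf Pf)_{J^R}\|_{L^2}\lesssim R^{-1},\qquad\limsup_{\varepsilon\to0}\|h\nabla(\mathbf Pf)_{J^R}\|_{L^2}\lesssim1. \tag{3.4}$$

*Proof.* Apply (3.3) to $g=\chi f$, with $\chi=1$ near the compact set. Then use the bounds $|1-\widehat J(\zeta/R)|\lesssim\min\{1,|\zeta|/R\}$ and $|\widehat J(\zeta/R)|\lesssim\min\{1,R/|\zeta|\}$. ∎

### 3.3. Kernel Estimate

We abbreviate $(u^\varepsilon)_J$ to $u_J$, and likewise for the other moments.

**Lemma 3.3.** *For every $J$ we have $\nabla\times u_J=O(1)$, the family $s_J$ is precompact in $L^2_{\rm loc}$, and*
$$\begin{aligned}
\varepsilon\partial_tu_J+c\nabla q_J&=\tfrac43\gamma_1\,\varepsilon\nabla(\nabla\cdot u_J)+o(1),\\
\varepsilon\partial_tq_J+c\nabla\cdot u_J&=\tfrac23\gamma_2\,\varepsilon\Delta q_J+o(1).
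\end{aligned}\tag{3.5}$$
*Moreover, let $I\times B\Subset\mathcal O$ with $B$ a ball. There $u_J=V+W$, where $\nabla\cdot V=0$, $\nabla\times W=0$, $V$ is precompact in $L^2(I\times B)$, and $\varepsilon\partial_tV\to0$ in $L^2(I\times B)$.*

*Proof.* Filter (3.1)–(3.2). By Lemma 3.1 and the rule above,
$$\begin{aligned}
\partial_tu_J+\varepsilon^{-1}c\nabla q_J-\gamma_1\nabla\cdot\sigma(u_J)&=-\nabla\cdot N_1,\\
\partial_tq_J+\varepsilon^{-1}c\nabla\cdot u_J-c\gamma_2\Delta\theta_J&=-c\nabla\cdot N_2,\\
\partial_ts_J-\gamma_2\Delta\theta_J&=-\nabla\cdot N_2,
\end{aligned}\tag{3.6}$$
where $(h\nabla)^lN_i=O(1)$ for all $l\geq0$. We use that $(\partial_t-\gamma\Delta+1)^{-1}$ maps $L^2(\mathbb R;H^{r-2})$ into $L^2(\mathbb R;H^r)$ for $\gamma>0$.

**Vorticity.** The field $\varpi:=\nabla\times u_J$ is bounded in $L^2H^{-1}_{\rm loc}$ and solves
$$(\partial_t-\gamma_1\Delta)\varpi=-\nabla\times(\nabla\cdot N_1).$$
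After multiplying by a cutoff, the case $r=0$ gives $\varpi=O(1)$. Hence $\partial_t\varpi$ is bounded in $L^2H^{-2}_{\rm loc}$. Applying the bound on $\varpi$ to the derivatives of $J$, we also obtain $\varepsilon\partial_t\varpi=O(1)$ and $\varepsilon\nabla\times\varpi=O(h)$.

**Entropy Mode.** Set
$$\tilde s:=s_J+\frac{\beta\gamma_2}c\,\varepsilon\nabla\cdot u_J=s_J+O(h).$$
Since $\theta_J=s_J+\beta q_J$, the terms $\Delta q_J$ cancel when the first and third equations of (3.6) are combined. Using $\varepsilon\nabla^2u_J=O(1)$, we find
$$(\partial_t-\gamma_2\Delta)\tilde s=\nabla\cdot O(1).$$
The case $r=1$ gives $\nabla\tilde s=O(1)$, and the Aubin–Lions lemma gives precompactness. Thus $s_J$ is precompact and $\nabla s_J=O(1)$. Applying the last bound to the derivatives of $J$ gives $\varepsilon\Delta s_J=O(h)$.

**Acoustic Modes.** Multiply the first two equations of (3.6) by $\varepsilon$, and use $\nabla\cdot\sigma(u_J)=\frac43\nabla(\nabla\cdot u_J)-\nabla\times\varpi$. This gives (3.5).

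**Decomposition.** For divergence-free $g\in L^2(B)$, let $\mathcal Kg$ solve
$$\nabla\times\mathcal Kg=g,\qquad\nabla\cdot\mathcal Kg=0,\qquad\mathcal Kg\cdot n|_{\partial B}=0 .$$
The operator $\mathcal K$ is bounded into $H^1(B)$ [9, Ch. I, §3], hence compact into $L^2(B)$. So for every $\eta>0$,
$$\|\mathcal Kg\|_{L^2}\le\eta\|g\|_{L^2}+C_\eta\|g\|_{H^{-2}}. \tag{3.7}$$
Put $V:=\mathcal K\varpi$ and $W:=u_J-V$. The family $\varpi$ is bounded in $L^2(I\times B)$ and precompact in $L^2(I;H^{-2}(B))$. Also, $\varepsilon\partial_t\varpi$ is bounded in the first space and is $O(\varepsilon)$ in the second. The claims on $V$ now follow from (3.7). ∎

### 3.4. Sound Measure

We pass to a subsequence along which $f$ and the quadratic products of its moments converge weakly. By Lemma 3.1, the limit of $f$ has the form $\mathfrak M[\rho,u,\theta]$. By (3.1), $\nabla\cdot u=0$ and $\nabla q=0$.

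Let $U:=(u^\varepsilon,q^\varepsilon)$. Along a further subsequence there is a nonnegative Hermitian matrix-valued measure $\mathfrak N$ on $\mathcal O\times\mathbb R^4$, finite over compact subsets of $\mathcal O$, such that
$$\lim U_J\otimes U_{J'}=\int\widehat J\,\overline{\widehat{J'}}\;\mathfrak N(\mathrm d\zeta)\qquad\text{for all }J,J'. \tag{3.8}$$
This is the semiclassical measure of [8, 17]. The different scalings of $t$ and $x$ do not affect its construction, which only uses that the commutator of a filter with a function in $C_c(\mathcal O)$ tends to zero in operator norm.

**Lemma 3.4.** *On $\{\zeta\ne0\}$ we have $\mathfrak N=(\omega,1)\otimes(\omega,1)\,\mathfrak n$. Here $\mathfrak n\ge0$ is even in $\zeta$ and carried by $\{\kappa^2=c^2|k|^2\}$, and $\omega:=-ck/\kappa$.*

*Proof.* Multiply (3.5) and the bound $\nabla\times u_J=O(1)$ by $h$. It follows that, almost everywhere, each vector $(\hat u,\hat q)$ in the range of $\mathfrak N$ satisfies
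$$\kappa\hat u+ck\hat q=0,\qquad\kappa\hat q+c\,k\cdot\hat u=0,\qquad k\times\hat u=0 .$$
If $\kappa=0$ and $k\neq0$, the vector is zero. If $\kappa\ne0$, then $\hat u=\omega\hat q$ and $(\kappa^2-c^2|k|^2)\hat q=0$. Evenness holds because $q^\varepsilon$ is real. ∎

We define $\mathfrak m$ as the image of $4\mathfrak n|_{\{\kappa<0\}}$ under $(\kappa,k)\mapsto k$. Then for every $\Phi$ that is even in $\zeta$,
$$\int_{\zeta\ne0}\Phi\,\mathfrak n(\mathrm d\zeta)=\frac12\int\Phi(-c|k|,k)\,\mathfrak m(\mathrm dk), \tag{3.9}$$
and $\omega=k/|k|$ on the right side. By the second bound in (3.4) and Fatou's lemma, $|k|^2\mathfrak m$ has finite mass over compact subsets of $\mathcal O$.

**Lemma 3.5.** *Let $J$ be even and $\psi(k):=\widehat J(-c|k|,k)$. Then*
$$c\,\nabla\cdot\lim(q_Ju_J)=-\alpha\int\psi^2|k|^2\,\mathfrak m(\mathrm dk). \tag{3.10}$$
*If also $\int J=1$, then*
$$\nabla\cdot\lim(u_J\otimes u_J)=\nabla\cdot(u\otimes u)+\nabla\pi_J-\frac\alpha c\int\psi^2|k|\,k\;\mathfrak m(\mathrm dk), \tag{3.11}$$
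*where $2\pi_J:=\lim|u_J|^2-|u|^2-\lim q_J^2$.*

*Proof.* Let $r$ and $r'$ denote the right sides of (3.5). Both are $O(1)$ and tend weakly to zero. Since $\frac43\gamma_1+\frac23\gamma_2=2\alpha$, Lemma 3.4 and (3.8)–(3.9) give
$$\lim(u_J\cdot r+q_Jr')=-\alpha\!\int\psi^2|k|^2\mathfrak m(\mathrm dk),\qquad\lim(q_Jr+u_Jr')=-\alpha\!\int\psi^2|k|k\,\mathfrak m(\mathrm dk). \tag{3.12}$$
The point $\zeta=0$ does not contribute, because the symbols vanish there.

**Energy Law.** From (3.5),
$$\tfrac\varepsilon2\partial_t\big(|u_J|^2+q_J^2\big)+c\nabla\cdot(q_Ju_J)=u_J\cdot r+q_Jr' .$$
Passing to the limit gives (3.10).

**Momentum Law.** On $I\times B$, Lemma 3.3 gives
$$\varepsilon\partial_tW+c\nabla q_J=r+o(1),\qquad\varepsilon\partial_tq_J+c\nabla\cdot W=r' .$$
Multiply the first equation by $q_J$ and the second by $W$, and add. Since $W$ is curl-free, we obtain, up to an error that tends to zero in $L^1$,
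$$\varepsilon\partial_t(q_JW)+c\nabla\cdot(W\otimes W)+\tfrac c2\nabla\big(q_J^2-|W|^2\big)=q_Jr+Wr' .$$
The field $V$ converges strongly, so $\lim Vr'=0$. Hence the limit of the right side is the second limit in (3.12).

Let $W_0$ be the weak limit of $W$. Strong convergence of $V$ also gives
$$\lim(u_J\otimes u_J)-u\otimes u=\lim(W\otimes W)-W_0\otimes W_0 .$$
The field $W_0$ is curl-free and divergence-free, so $\nabla\cdot(W_0\otimes W_0)=\frac12\nabla|W_0|^2$. Combining these facts proves (3.11) on $I\times B$. The formula does not involve $V$ or $W$, so it holds on all of $\mathcal O$. ∎

### 3.5. Proofs of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.*

**Transport Equation.** Let $J$ be even with $\int J=0$. By (3.8)–(3.9),
$$\lim(q_Ju_J)=\frac12\int\psi^2\frac k{|k|}\,\mathfrak m(\mathrm dk).$$
So (3.10) is the last equation of (1.3) integrated against $\psi^2$. By polarization the same holds for products $\psi_1\psi_2$. These products span an algebra that is dense in $C_0(\mathbb R^3\setminus\{0\})$, by the Stone–Weierstrass theorem. The transport equation follows.

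**Fluid Equations.** By Lemma 3.1 and (A.2), $\Gamma[f,f]-\Gamma[\mathbf Pf,\mathbf Pf]\to0$ in $L^1_{\rm loc}(\mathcal O;L^2_{1/\nu})$. Also $Zf^\perp\to0$ in distributions. Therefore (3.1), (3.2) and (C.3) give
$$\begin{aligned}
\partial_tu+\nabla\cdot\lim(u^\varepsilon\otimes u^\varepsilon)-\gamma_1\Delta u&=0,\\
\partial_ts+\nabla\cdot\lim(u^\varepsilon\theta^\varepsilon)-\gamma_2\Delta\theta&=0,
\end{aligned}$$
where the first equation is tested against compactly supported divergence-free fields.

By (3.4), replacing the moments in these two products by their filtered versions, with $J=J^R$, makes an error of order $1/R$ in $L^1_{\rm loc}$. For the first product we use (3.11). For the second, the precompactness of $s_J$ and (3.10) give
$$\nabla\cdot\lim(u_J\theta_J)=\nabla\cdot(us)+\beta\nabla\cdot\lim(u_Jq_J)=\nabla\cdot(u\theta)-\frac{2\alpha}5\int\psi^2|k|^2\,\mathfrak m(\mathrm dk).$$
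Here we used $\nabla q=0$ and $\nabla\cdot u=0$.

Now let $R\to\infty$, so that $\psi\to1$ boundedly. Dominated convergence and de Rham's theorem give (1.3), with $P=cq$ and $s=\theta-\frac25P$. ∎

*Proof of Theorem 1.2.* Let
$$g(t):=\int J_0(\tau)f(t-\varepsilon^{3/2}\tau)\,\mathrm d\tau .$$
Then $Zg+\varepsilon^{-1}\mathcal L[g]$ is orthogonal to $\mathcal N$ and bounded in $L^2(I\times\Omega;L^2_{1/\nu})$ for every $I\Subset(0,T)$. Green's formula with a cutoff $\phi\in C_c^\infty(0,T)$ gives
$$\varepsilon^{-1}\|\phi g^\perp\|_\nu^2\lesssim\|\phi g\|^2_{L^2((0,T)\times\gamma_-)}+\varepsilon+\|\phi g^\perp\|_\nu .$$
By (1.4), it follows that $|g^\perp|_\nu=o(h)$. Hence $h|Zg|_{1/\nu}=o(1)$, and (3.3) shows that $h\nabla(\mathbf Pg)_J=o(1)$ for every $J$.

By (3.8), this means $|k|^2|\widehat J(\zeta)|^2|\widehat{J_0}(\kappa)|^2\,\mathfrak n=0$. For each $\kappa\ne0$ there is an admissible $J_0$ with $\widehat{J_0}(\kappa)\neq0$. Thus $\mathfrak m=0$. ∎

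## 4. Flexibility of the Limits

In this section $\Omega$ is bounded and smooth. For a unit vector $\omega$ let
$$e_\omega:=2^{-1/2}\mu^{1/2}\big(v\cdot\omega+\tfrac c5|v|^2\big)\in\mathcal N .$$
Its moments are $(u,q,s)=2^{-1/2}(\omega,1,0)$.

**Proposition 4.1.** *Let $k_1,\dots,k_n\ne0$ and $\omega_i:=k_i/|k_i|$. Let $b_i\in C^\infty([0,T]\times\overline\Omega)$ be real functions with pairwise disjoint supports in time, satisfying*
$$c\,\omega_i\cdot\nabla b_i+\alpha|k_i|^2b_i=0 .$$
*Let $(\rho,u,\theta,p)$ be a smooth solution of (1.3) on $[0,T]\times\overline\Omega$ with $\mathfrak m=\sum_ib_i^2\delta_{k_i}$. Then for small $\varepsilon$ there is a nonnegative mild solution of (1.1) with*
$$f^\varepsilon=\mathfrak M[\rho,u,\theta]+\sqrt2\sum_ib_i\,e_{\omega_i}\cos\frac{k_i\cdot x-c|k_i|t/\varepsilon}h+O(h) \tag{4.1}$$
*in the norm $\|w\cdot\|_\infty$. The same expansion holds for $f_b^\varepsilon$, and*
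$$\varepsilon^{3/2}\|w\,\partial_tf_b^\varepsilon\|_\infty\le C\max_i|k_i|\|b_i\|_\infty+O(h)$$
*with a universal constant $C$. If $\rho,u,\theta$ and all $b_i$ vanish near $t=0$, then $f^\varepsilon|_{t=0}=0$.*

### 4.1. Asymptotic Analysis

Near any given time at most one beam is present, so we drop the index $i$. Put
$$y:=\frac{k\cdot x-c|k|t/\varepsilon}h,\qquad D:=v\cdot k-c|k|,\qquad e:=e_\omega .$$
Inserting $\sum_jh^jf_j(t,x,y,v)$ into (1.2) gives
$$\mathcal L[f_j]+D\partial_yf_{j-1}+v\cdot\nabla_xf_{j-2}+\partial_tf_{j-4}=\sum_{l+l'=j-2}\Gamma[f_l,f_{l'}], \tag{$E_j$}$$
where $f_j:=0$ for $j<0$. We write $f_j=\bar f_j+\tilde f_j$, where $\bar f_j$ is the mean in $y$.

**Lemma 4.2.** *There are real profiles solving $(E_j)$ in $[0,T]\times\overline\Omega$ for all $j$, with*
$$f_0=\mathfrak M[\rho,u,\theta]+\sqrt2\,b\,e\cos y .$$
*Each $f_j$ is a finite sum of products of a smooth function of $(t,x)$, an exponential $e^{ily}$, and an element of the class $\mathcal X$ of Appendix A. Each $\tilde f_j$ is supported in the time support of the beams. If the data vanish near $t=0$, so do all $f_j$.*

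*Proof.* By (3.1), the symmetric operator $\mathbf PD\mathbf P$ on $\mathcal N$ has eigenvalues $0$, $-c|k|$ (three times) and $-2c|k|$. Its kernel is $\mathbb Re$. A direct computation gives
$$De=2^{-1/2}|k|\big(\overline{\mathscr B}:\omega\otimes\omega+\beta\,\overline{\mathscr A}\cdot\omega\big).$$
Together with (C.1), this yields
$$\langle\mathcal L^{-1}[De],De\rangle=\alpha|k|^2,\qquad\langle e,ve\rangle=c\omega. \tag{4.2}$$

Let $(u_j,q_j,s_j)$ be the moments of $\bar f_j$, and $\theta_j:=s_j+\beta q_j$. The $\mathbf P$-part of the mean of $(E_{j+2})$ is
$$\begin{aligned}
&\partial_tu_{j-2}+c\nabla q_j+\nabla\cdot\langle\overline{\mathscr B},\bar f_j\rangle=0,\\
&\partial_tq_{j-2}+c\nabla\cdot u_j+\beta\nabla\cdot\langle\overline{\mathscr A},\bar f_j\rangle=0,\\
&\partial_ts_{j-2}+\tfrac25\nabla\cdot\langle\overline{\mathscr A},\bar f_j\rangle=0.
\end{aligned}\tag{$M_j$}$$
Take $q_0:=P/c$ and $q_1:=0$. The equations $(E_0)$ and $(E_1)$ force $\bar f_0^\perp=\bar f_1^\perp=0$. So the first and third equations of $(M_0)$ and $(M_1)$ hold.

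Suppose that $f_0,\dots,f_{j-1}$, $q_j$ and $q_{j+1}$ are known. We determine $f_j$ and $q_{j+2}$ in four steps.

**Step 1: Non-Kernel Part.** The $(\mathbf I-\mathbf P)$-part of $(E_j)$ determines $f_j^\perp$.

**Step 2: Polarization.** Consider the $\mathbf P$-part of the oscillating part of $(E_{j+1})$. Its components orthogonal to $e$ determine $\mathbf P\tilde f_j$ up to a term $a_j(t,x,y)e$. Its $e$-component does not involve $\mathbf P\tilde f_j$. That component is trivial for $j=0$, and otherwise it was imposed in Step 3 at order $j-1$.

**Step 3: Amplitude.** We impose the $e$-component of the oscillating part of $(E_{j+2})$, with $\tilde f_{j+1}^\perp$ expressed through Step 1. By (4.2), it reads
$$c\,\omega\cdot\nabla a_j-\alpha|k|^2\partial_y^2a_j=\text{known terms}.$$
For $j=0$ the right side vanishes, and $a_0=\sqrt2\,b\cos y$ is a solution. For $j\ge1$ we extend the right side smoothly in $x$. We then integrate each Fourier mode in $y$ along the lines of direction $\omega$, starting from zero on the plane $\omega\cdot x=0$. No integration in time occurs, so the time support is preserved.

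**Step 4: Mean Flow.** We impose the second equation of $(M_j)$ and the first and third equations of $(M_{j+2})$. In them, $\bar f^\perp_{j+2}$ is expressed through the mean of $(E_{j+2})$, which involves only $f_0,\dots,f_j$.

For $j=0$, formulas (C.1)–(C.3) give
$$\begin{aligned}
\langle\overline{\mathscr B},\bar f_2\rangle&=u\otimes u-\gamma_1\sigma(u)+\tfrac12b^2\,\omega\otimes\omega-\tfrac13\big(|u|^2+\tfrac12b^2\big)\mathrm I,\\
\tfrac25\langle\overline{\mathscr A},\bar f_2\rangle&=u\theta-\gamma_2\nabla\theta+\tfrac\beta2b^2\omega .
\end{aligned}$$
Since $\omega\cdot\nabla b^2=-2\alpha|k|^2b^2/c$, the imposed equations are exactly (1.3). They determine $q_2$, which we normalize to have mean zero.

For $j\ge1$ we obtain the linear system
$$\begin{aligned}
&\nabla\cdot u_j=\text{known},\\
&\partial_tu_j+\nabla\cdot(u\otimes u_j+u_j\otimes u)-\gamma_1\nabla\cdot\sigma(u_j)+\nabla\big(cq_{j+2}-\tfrac23u\cdot u_j\big)=\text{known},\\
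&\partial_ts_j+\nabla\cdot(u\theta_j+u_j\theta)-\gamma_2\Delta\theta_j=\text{known}.
\end{aligned}$$
No boundary condition is required. We extend the coefficients and the right sides to a large torus by a linear extension operator in $x$. We also correct the prescribed divergence outside $\overline\Omega$ so that it has mean zero. The gradient part of $u_j$ is then explicit. Its solenoidal part and $s_j$ solve linear parabolic equations with smooth coefficients, for which we take zero initial data.

All four steps preserve the stated form of the profiles and their vanishing near $t=0$. ∎

### 4.2. Remainder Estimate

*Proof of Proposition 4.1.* Let $f_a:=\sum_{j\le11}h^jf_j$, evaluated at the phase $y$. It solves (1.2) up to a residual $S$ with $\|wS\|_\infty\lesssim\varepsilon^5$. Constants in this proof may depend on the profiles.

**Initial and Boundary Data.** We prescribe the initial and in-flow values of
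$$g:=\max\{f_a,\,-\varepsilon^{-1}\mu^{1/2}\},$$
so that the data for $\mathfrak F$ are nonnegative. Since $|f_a|\lesssim\mu^{1/2-1/24}$,
$$|g-f_a|\le|f_a|\big(\varepsilon\mu^{-1/2}|f_a|\big)^5\lesssim\varepsilon^5w^{-1}.$$
Also $|\partial_tg|\le|\partial_tf_a|$, which gives the stated bound on $\partial_tf_b^\varepsilon$.

The remainder $\mathcal R:=f^\varepsilon-f_a$ has data of size $\varepsilon^5$ and solves
$$Z\mathcal R+\varepsilon^{-1}\mathcal L[\mathcal R]=\Gamma[2f_a+\mathcal R,\mathcal R]-S .$$
Suppose that the solution exists on $[0,t_1]$ with $\|wf^\varepsilon\|_\infty\le M_1$, where $M_1$ is independent of $\varepsilon$.

**Energy Estimate.** By (A.1), (A.2) and $\Gamma\perp\mathcal N$,
$$\frac{\mathrm d}{\mathrm dt}\|\mathcal R\|_{L^2}^2+\frac{\delta}{\varepsilon^2}\|\mathcal R^\perp\|_\nu^2\lesssim\varepsilon^9+\varepsilon^{-1}\big(\|\mathcal R\|_{L^2}+\|\mathcal R^\perp\|_\nu\big)\|\mathcal R^\perp\|_\nu+\varepsilon^4\|\mathcal R\|_{L^2}$$
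for some $\delta>0$. Young's and Gronwall's inequalities give $\sup_t\|\mathcal R\|_{L^2}\lesssim\varepsilon^4$ for small $\varepsilon$.

**$L^\infty$ Estimate.** By Lemma A.1 and (A.3),
$$\|w\mathcal R\|_\infty\lesssim\varepsilon^5+\varepsilon\|w\mathcal R\|_\infty+\varepsilon^{5/2}.$$
Hence $\|w\mathcal R\|_\infty\lesssim\varepsilon^{5/2}$.

**Synthesis.** Let $M_0:=1+\sup_{\varepsilon\le1}\|wf_a\|_\infty$. By the local theory in Appendix A, a nonnegative solution bounded by $M_0$ extends for a further time $t_0\varepsilon^2$ with the bound $M_1:=C_0M_0$. For small $\varepsilon$, the estimates above restore the bound $M_0$ on the longer interval. Iterating, we reach the time $T$, and (4.1) follows. ∎

### 4.3. Superposition of Beams

For a beam as in Proposition 4.1, put
$$I:=\alpha|k|^2b^2,\qquad\lambda:=2\alpha|k|^2/c .$$
Then $\omega\cdot\nabla I+\lambda I=0$. In (1.3) this beam contributes the force $I\omega/c$ and the heat source $\frac25I$. Every $\lambda>0$ is obtained by a suitable choice of $|k|$.

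Fix an open ball $B\supset\overline\Omega$. We extend functions from $\overline\Omega$ by a fixed linear extension operator in $x$, with values supported in a fixed compact set.

**Lemma 4.3.** *Let $(G,H)\in C^\infty([0,T]\times\overline\Omega;\mathbb R^3\times\mathbb R)$, and let $N>0$ bound its norm in $C([0,T];C^{10}(\overline\Omega))$. There are a constant $\Lambda\simeq N$ and a smooth function $\pi$ with the following property.*

*For each $\eta>0$ there are finitely many unit vectors $\omega_i$, numbers $\lambda_i\in(0,1]$ and positive smooth functions $I_i$ on $[0,T]\times\overline B$ such that $\omega_i\cdot\nabla I_i+\lambda_iI_i=0$ and*
$$\sum_i\frac{\|I_i\|_\infty}{\lambda_i}\le CN,\qquad\Big\|\sum_i(\omega_i,1)I_i-(G+\nabla\pi,\,H+\Lambda)\Big\|_{C([0,T];C^5(\overline B))}\le\eta. \tag{4.3}$$
*The constant $C$ depends only on $\Omega$.*

*Proof.* Let $d\in\mathbb R^3$ with $0<|d|\le1$, and let $\Lambda>0$. Both are fixed below. Take $\chi_1\in C_c^\infty(\mathbb R^3)$ with $\chi_1=1$ on $\overline B$, and write
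$$e^{d\cdot x}\Big(G,\;H+\Lambda\chi_1(1-e^{-d\cdot x})\Big)=\int(\hat G,\hat H)(t,\xi)\,e^{i\xi\cdot x}\,\mathrm d\xi .$$
Then $|(\hat G,\hat H)|\le C_1(N+\Lambda|d|)\langle\xi\rangle^{-10}$.

**Signed Decomposition.** Let $\xi$ not be parallel to $d$, and let $\varphi$ be the angle between them. Put $z:=-d+i\xi$ and $\hat\pi:=-(\hat G\cdot\xi)/(z\cdot\xi)$. Since $|z\cdot\xi|\ge|\xi|^2$,
$$|\hat\pi|\le|\hat G|/|\xi|,\qquad|z\hat\pi|\le(1+|\xi|^{-1})|\hat G|,\qquad(\hat G+z\hat\pi)\cdot\xi=0 .$$

Let $\omega_0$ be the direction of the projection of $d$ onto $\xi^\perp$. Let $\omega_{\pm}$ be its rotations by $\pm45^\circ$ in that plane. The three vectors $(\omega_l,1)$ form a basis of $\xi^\perp\times\mathbb R$ whose dual basis is uniformly bounded. Hence
$$(\hat G+z\hat\pi,\,\hat H)=\sum_{l\in\{0,\pm\}}c_l(t,\xi)\,(\omega_l,1),$$
where
$$2|c_l|\le\Xi(\xi):=C_2(N+\Lambda|d|)(1+|\xi|^{-1})\langle\xi\rangle^{-10}.$$
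The function $\operatorname{Re}(c_le^{z\cdot x})$ solves $\omega_l\cdot\nabla I+\lambda I=0$ with
$$\lambda=\omega_l\cdot d\in\big[\,2^{-1/2}|d|\sin\varphi,\;|d|\,\big].$$
Summing over $l$ and integrating in $\xi$, these signed beams produce on $\overline B$ the pair
$$\big(G+\nabla\pi_0,\;H+\Lambda-\Lambda e^{-d\cdot x}\big),\qquad\pi_0:=\operatorname{Re}\int\hat\pi\,e^{z\cdot x}\,\mathrm d\xi .$$

**Positivity.** Add $\Xi e^{-d\cdot x}$ to each of these intensities. This makes them positive and preserves their equations.

For each $(\xi,l)$, also add a beam of intensity $\Xi e^{-d\cdot x}$, whose direction is $\omega_l$ rotated by $180^\circ$ about $d$. The added terms then contribute a multiple of $d\,e^{-d\cdot x}$ to the first component, which is a gradient. To the second component they contribute $\Lambda_1e^{-d\cdot x}$, where
$$\Lambda_1=6\int\Xi\,\mathrm d\xi=:C_3(N+\Lambda|d|).$$

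Fix $|d|:=\min\{1,1/(4C_3)\}$ and $\Lambda:=4C_3N$, so that $\Lambda_1\le\Lambda/2$. Add one last beam, of direction $d/|d|$ and intensity $(\Lambda-\Lambda_1)e^{-d\cdot x}$. Its first component is again a gradient. The total is now exactly $(G+\nabla\pi,H+\Lambda)$ for a smooth function $\pi$.

**Discretization.** Since $1/\sin\varphi$ is integrable on the sphere,
$$\int\Xi(\xi)\,\frac{\langle\xi\rangle^5}{\sin\varphi}\,\mathrm d\xi\lesssim N .$$
The integrands above are continuous in $\xi\notin\mathbb Rd$, with values in $C([0,T];C^5(\overline B))$. Riemann sums over large compact subsets of $\mathbb R^3\setminus\mathbb Rd$ therefore give (4.3). ∎

### 4.4. Proof of Theorem 1.3

We first prove (i). Apply Lemma 4.3 to
$$G:=c\,(\partial_tu+u\cdot\nabla u-\gamma_1\Delta u),\qquad H:=\tfrac52(\partial_t\theta+u\cdot\nabla\theta-\gamma_2\Delta\theta),$$
and set $P:=-\Lambda t$. The left side of the temperature equation in (1.3) then equals $\frac25(H+\Lambda)$.

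**Switching.** Fix $\eta>0$ and take the beams given by the lemma. Define $k_i$ by $k_i/|k_i|=\omega_i$ and $2\alpha|k_i|^2=c\lambda_i$. Let $p_i$ be proportional to $\|I_i\|_\infty/\lambda_i$, with $\sum_ip_i=1$.

Choose smooth $1$-periodic functions $\phi_i$ with disjoint supports, $\int_0^1\phi_i^2=1$ and $\phi_i^2\le2/p_i$. For a large integer $n$ put
$$b_i:=\phi_i(nt)\Big(\frac{I_i}{\alpha|k_i|^2}\Big)^{1/2}.$$
These functions satisfy the hypotheses of Proposition 4.1. By (4.3),
$$\|b_i\|_\infty^2\lesssim N,\qquad|k_i|\lesssim1,\qquad\text{uniformly in }i,\eta,n. \tag{4.4}$$
Take $\chi\in C_c^\infty(B)$ equal to $1$ on $\overline\Omega$, and let
$$(\Phi,\Psi):=\chi\Big(\sum_i(\omega_i,1)\,\phi_i(nt)^2I_i-(G+\nabla\pi,\,H+\Lambda)\Big).$$
By (4.3) and periodic averaging,
$$\sup_{t\le T}\Big\|\int_0^t(\Phi,\Psi)\,\mathrm dt'\Big\|_{H^5}\le C\eta+C_\eta/n. \tag{4.5}$$

**Fluid Correction.** Extend $u$ and $\theta$ smoothly to a torus containing $B$. There we solve, with zero initial data,
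$$\begin{aligned}
&\partial_tu'+(u+u')\cdot\nabla u'+u'\cdot\nabla u-\gamma_1\Delta u'+\nabla p'=\Phi/c,\qquad\nabla\cdot u'=0,\\
&\partial_t\theta'+(u+u')\cdot\nabla\theta'+u'\cdot\nabla\theta-\gamma_2\Delta\theta'=\tfrac25\Psi .
\end{aligned}$$
Subtract from $u'$ the Leray projection of $\int_0^t\Phi/c$, and subtract $\frac25\int_0^t\Psi$ from $\theta'$. By (4.5), the new unknowns solve equations whose sources are small in $C([0,T];H^3)$.

The $H^3$ energy estimate then shows that the solution exists and is smooth on $[0,T]$, provided $\eta$ is small and $n$ is large. It also shows that $(u',\theta')\to0$ uniformly as $n\to\infty$ and then $\eta\to0$.

In $\Omega$, the fields $u+u'$ and $\theta+\theta'$ solve (1.3) with $P=-\Lambda t$ and $\mathfrak m=\sum_ib_i^2\delta_{k_i}$.

**Diagonal Argument.** Apply Proposition 4.1 for each such pair $(\eta,n)$. As $\varepsilon\to0$, the cosines in (4.1) tend weakly to zero, both in $\mathcal O$ and on $(0,T)\times\partial\Omega$.

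At most one $b_i$ is nonzero at any time. By (4.4), the left side of the bound in (1.5) is therefore at most
$$M:=C\big(\|(u,\theta)\|_\infty+NT+N^{1/2}\big)$$
for $\varepsilon\le\varepsilon_0(\eta,n)$, with $C$ independent of $\eta$ and $n$.

The weak-$*$ topology is metrizable on bounded sets. We can thus choose $\eta(\varepsilon)\to0$ and $n(\varepsilon)\to\infty$ so that (1.5) holds. Since $N$ can be taken small when $\|(u,\theta)\|_{C^{12}}$ is small, this proves (i).

**Equilibrium Data.** For (ii), apply Lemma 4.3 with the same $G$ and with $H=0$. Let $\chi_0(t)\in[0,1]$ be smooth, vanishing near $t=0$ and equal to $1$ on the time support of $u$. Multiply every $b_i$ by $\chi_0$. The target pair becomes $(G+\nabla(\chi_0^2\pi),\,\Lambda\chi_0^2)$.

Take $P=0$, and let $\theta$ solve
$$\partial_t\theta+u\cdot\nabla\theta-\gamma_2\Delta\theta=\tfrac25\Lambda\chi_0^2$$
with zero initial and boundary values. This solution is smooth and vanishes near $t=0$.

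We repeat the three steps above. All the fields vanish near $t=0$, so $f^\varepsilon|_{t=0}=0$. In the diagonal argument we also include the weak-$*$ convergence of $f_b^\varepsilon$. Its limit is the trace of $\mathfrak M[-\theta,u,\theta]$, which is zero. ∎

## Appendix A. Linearized Boltzmann Operator

Let $Q^*$ be the symmetrized hard-sphere collision operator. Set
$$\Gamma[f,g]:=\mu^{-1/2}Q^*[\mu^{1/2}f,\mu^{1/2}g],\qquad\mathcal L[f]:=-2\Gamma[\mu^{1/2},f]=\nu f-K[f],$$
where $\nu\simeq\langle v\rangle$. The operator $\mathcal L$ is symmetric, with null space $\mathcal N=\{\mathfrak M[\rho,u,\theta]\}$. We write $\mathbf P$ for the orthogonal projection onto $\mathcal N$. We have $\Gamma[f,g]\perp\mathcal N$ and the following standard bounds [3, 10, 11]:
$$\langle\mathcal L[g],g\rangle\gtrsim|g^\perp|_\nu^2,\qquad|\mathcal L[g]|_{1/\nu}\lesssim|g^\perp|_\nu, \tag{A.1}$$
$$|\Gamma[f,g]|_{1/\nu}\lesssim|f|_\nu|g|_\nu. \tag{A.2}$$
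For $w_a:=\mu^{-a}$ with $0<a<\frac12$, and with $\mathsf k$ the kernel of $K$,
$$\|\nu^{-1}w_a\Gamma[f,g]\|_\infty\lesssim\|w_af\|_\infty\|w_ag\|_\infty,\qquad\int|\mathsf k(v,v_*)|\frac{w_a(v)}{w_a(v_*)}\,\mathrm dv_*\lesssim\langle v\rangle^{-1}. \tag{A.3}$$
The second bound also holds for $a=0$. It remains true with an extra factor $e^{\delta|v-v_*|^2}$ for small $\delta$. In addition, $K$ maps $L^2$ into $L^\infty$.

**The Class $\mathcal X$.** Let $\mathcal X:=\{g:\ w_ag\in L^\infty\text{ for all }a<\frac12\}$. It is stable under $\Gamma$, under multiplication by polynomials, and under $\mathcal L^{-1}(\mathbf I-\mathbf P)$. To see the last property, let $\mathcal L[g]=g_0\in\mathcal X$. Then $g=\nu^{-1}(K[g]+g_0)$ is bounded. Apply (A.3) with the weight $\min\{w_a,n\}$, absorb the region of large $|v|$, and let $n\to\infty$.

**Local Theory.** There are constants $\delta_0,t_0,C_0>0$ with the following property. Suppose that the initial and in-flow data for $\mathfrak F$ are nonnegative and satisfy $\|wf^\varepsilon\|_\infty\le M_0\le\delta_0/\varepsilon$. Then there is a nonnegative mild solution on $[0,t_0\varepsilon^2]$ with $\|wf^\varepsilon\|_\infty\le C_0M_0$. This is the gain–loss iteration of [11], applied to $\varepsilon f^\varepsilon$ in the variables $(t/\varepsilon^2,x/\varepsilon)$. Its constants come from (A.3) and do not depend on the domain.

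**Lemma A.1** ([11]; see also [7] and [18, §4.7]). *Let $\mathcal R$ be a mild solution of $Z\mathcal R+\varepsilon^{-1}\mathcal L[\mathcal R]=S$ on $[0,t_1]$, with $w\mathcal R$ bounded. Then, uniformly in $\varepsilon$ and $t_1$,*
$$\|w\mathcal R\|_\infty\lesssim\|w\mathcal R|_{t=0}\|_\infty+\|w\mathcal R|_{\gamma_-}\|_\infty+\varepsilon\|\nu^{-1}wS\|_\infty+\varepsilon^{-3/2}\sup_t\|\mathcal R(t)\|_{L^2}.$$

*Proof.* We recall the argument. Iterate Duhamel's formula twice along backward characteristics, stopped at the boundary or at $t=0$. Measure the two flight times $\tau,\tau'$ in units of $\varepsilon^2$. Every term except the one containing $K$ twice is bounded by the data and the source.

In the remaining term, discard the regions where a velocity exceeds a multiple of $n$ or where $\tau'\notin[1/n,n]$. Then replace the kernels by bounded ones. By (A.3), the total error is a multiple of $\|w\mathcal R\|_\infty$ that tends to zero as $n\to\infty$.

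On what is left, the change of variables $v_*\mapsto x-\varepsilon\tau v-\varepsilon\tau'v_*$ has Jacobian at least $(\varepsilon/n)^3$. The Cauchy–Schwarz inequality gives the last term of the estimate. ∎

## Appendix B. Inner Products and Norms

The bracket $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\mathbb R^3_v)$, with norm $|\cdot|_2$. The spaces $L^2_\nu$ and $L^2_{1/\nu}$ have norms $|g|_\nu:=|\nu^{1/2}g|_2$ and $|g|_{1/\nu}:=|\nu^{-1/2}g|_2$. Double bars include integration, or the essential supremum, in the remaining variables.

The incoming boundary is $\gamma_-:=\{(x,v)\in\partial\Omega\times\mathbb R^3:v\cdot n<0\}$, with measure $|v\cdot n|\,\mathrm dv\,\mathrm dS$. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $\varepsilon$.

## Appendix C. Symbols and Constants

Let
$$\overline{\mathscr A}:=\tfrac12v(|v|^2-5)\mu^{1/2},\qquad\overline{\mathscr B}:=\big(v\otimes v-\tfrac13|v|^2\mathrm I\big)\mu^{1/2},$$
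and let $\mathscr A:=\mathcal L^{-1}[\overline{\mathscr A}]$ and $\mathscr B:=\mathcal L^{-1}[\overline{\mathscr B}]$. The transport coefficients are defined by
$$\langle\mathscr B_{ij},\overline{\mathscr B}_{lm}\rangle=\gamma_1\big(\delta_{il}\delta_{jm}+\delta_{im}\delta_{jl}-\tfrac23\delta_{ij}\delta_{lm}\big),\qquad\langle\mathscr A_i,\overline{\mathscr A}_j\rangle=\tfrac52\gamma_2\delta_{ij}. \tag{C.1}$$
By parity, $\langle\mathscr A,\overline{\mathscr B}\rangle=0$. For $g=\mathfrak M[\rho,u,\theta]$ we have [2]
$$(v\cdot\nabla_xg)^\perp=\overline{\mathscr B}:\nabla u+\overline{\mathscr A}\cdot\nabla\theta, \tag{C.2}$$
$$\langle\mathscr B,\Gamma[g,g]\rangle=u\otimes u-\tfrac13|u|^2\mathrm I,\qquad\langle\mathscr A,\Gamma[g,g]\rangle=\tfrac52u\theta. \tag{C.3}$$
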